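\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Sph{\mathbb{S}^2}
\newcommand\Disc{\mathbb{D}^2}
\newcommand\Ham{\mathrm{Ham}}
\newcommand\Hameo{\mathrm{Hameo}}
\newcommand\Cal{\mathrm{Cal}}
\newcommand\rot{\mathrm{rot}}
\newcommand\ii{\mathrm{i}}
\newcommand\e{\mathrm{e}}
\renewcommand\d{\mathrm{d}}
\newcommand\eps{\varepsilon}
\newcommand\norm[1]{\left\|#1\right\|}
\newcommand\set[1]{\left\{#1\right\}}

\begin{document}
\title{\Large\bfseries Link Spectral Invariants and Commutators of Area-Preserving Homeomorphisms --- An Approach through Indefinite Hermitian Forms}
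\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the commutator subgroup of the group of area-preserving homeomorphisms of the disc or the sphere is strictly smaller than the normal subgroup $N$ defined by the subleading asymptotics of link spectral invariants. This answers a question of Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith. In fact $N$ surjects onto $\R$, so it is neither perfect nor simple. The examples are hameomorphisms which are smooth away from one point, and their Calabi invariant and all their link invariants $f_k$ are exactly zero. They are detected by rotation numbers on spaces of closed $1$-forms with values in a prequantum line bundle.
\end{abstract}

\section{Introduction}
In 1980, \textsc{Fathi} \cite{Fat80} proved that the compactly supported volume-preserving homeomorphisms of a ball of dimension at least three form a simple group. Dimension two resisted for forty years. Let $G$ be the group of area- and orientation-preserving homeomorphisms of the sphere $\Sph$, or the group of compactly supported area-preserving homeomorphisms of the disc $\Disc$. \textsc{Cristofaro-Gardiner, Humili\`ere and Seyfaddini} \cite{CHS24a,CHS24b} showed that $G$ is not simple. Its commutator subgroup $[G,G]$ is simple \cite[Theorem 1.10]{CHMSSb}, and one would like to recognise its elements. For diffeomorphisms of the disc this was achieved by \textsc{Banyaga} \cite{Ban78}: the commutator subgroup is the kernel of the Calabi homomorphism $\Cal$.

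A natural candidate for homeomorphisms comes from the group $\Hameo$ of \textsc{Oh and M\"uller} \cite{OM07}, whose elements are generated by continuous Hamiltonians. It was analysed by \textsc{Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith} \cite{CHMSSa,CHMSSb}. From the Floer homology of links of $k$ circles they obtained continuous homogeneous quasimorphisms
\begin{displaymath}
f_k\colon G\to\R,\qquad k\ge1;
\end{displaymath}
similar invariants are due to \textsc{Polterovich and Shelukhin} \cite{PS23}. The limit of the $f_k$ extends $\Cal$ to $\Hameo(\Disc)$. The next term in the asymptotics gives a smaller normal subgroup,
\begin{displaymath}
N(\Disc)=\set{\varphi\in\Hameo(\Disc):\Cal(\varphi)=0,\ \sup_k k|f_k(\varphi)|<\infty},
\end{displaymath}
and an analogous bound on differences of the $f_k$ defines $N(\Sph)\subseteq\Hameo(\Sph)$. The outcome of \cite{CHMSSb} is
\begin{equation}\label{eq:chain}
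[G,G]\subseteq N(\Disc)\subsetneq\ker\Cal,\qquad\qquad
[G,G]\subseteq N(\Sph)\subsetneq\Hameo(\Sph)
\end{equation}
for the disc and the sphere respectively. Whether the first inclusions are proper was left open in \cite[Section 1.6]{CHMSSb}. Equality would have described the simple group $[G,G]$ by spectral invariants, as a counterpart of Banyaga's theorem. Related work concerns the larger subgroups: \textsc{Buhovsky} \cite{Buh23} separated $\Hameo(\Sph)$ from the finite energy homeomorphisms, and \textsc{Mak and Trifa} \cite{MT23} carried the non-simplicity of $\Hameo$ over to positive genus.

The present paper shows that both first inclusions in \eqref{eq:chain} are proper. More is true. No condition on the decay of $f_k(\varphi)$ can force a hameomorphism $\varphi$ into $[G,G]$, because there is a homomorphism $G\to\R$ which takes every real value on the set
\begin{equation}\label{eq:Z}
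\mathcal{Z}=\set{\varphi\in\Hameo(\Disc):\Cal(\varphi)=0,\ f_k(\varphi)=0\mbox{ for all }k\ge1}.
\end{equation}
This is Theorem \ref{th:main} below.

For the proof we compare the link invariants with a second sequence of quasimorphisms. The closed $1$-forms with values in a prequantum line bundle of degree $n$ carry an invariant Hermitian form with exactly $n-1$ positive directions. This gives a rotation number $\nu_n$. On twist maps, $\nu_n$ agrees with the invariant of links of $n-1$ circles. The latter is small when the Hamiltonian is uniformly small. In contrast, $\nu_n$ can be large for such a Hamiltonian, as a computation with two thin Dehn twists shows. An infinite product of these examples is a hameomorphism on which the two sequences drift apart, which is impossible on $[G,G]$. Finally, an infinite twist with a continuous Hamiltonian cancels all the $f_k$ and leaves the difference of the two sequences unchanged.

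Several ingredients have predecessors. The rotation number of an indefinite unitary group goes back to \textsc{Guichardet and Wigner} \cite{GW78}; see \cite{BG92} for the associated type of quasimorphism and \cite{DLP23} for the geometry in infinite dimension. For flat line bundles on punctured spheres, our Hermitian form is that of \textsc{Deligne and Mostow} \cite{DM86} and \textsc{Thurston} \cite{Thu98}, and the limit of thin twists is a version of the Picard--Lefschetz formula. \textsc{Gambaudo and Ghys} \cite{GG04} built quasimorphisms on groups of area-preserving maps from signatures of braids, and prequantum bundles appear in connection with quasimorphisms in \cite{Py06,Cha19}. The passage from quasimorphisms of uniformly bounded defect to homomorphisms, and the use of infinite twists to prescribe values of the $f_k$, are taken from \cite{CHMSSb}.

\section{Area-preserving maps and quasimorphisms}
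We first fix notation. The round sphere $\Sph$ carries the area form $\omega$ of total area $1$. Let $o$ be the north pole, and let $z\colon\Sph\to[0,1]$ assign to a point the area of the cap around $o$ bounded by its parallel. We put $\Disc=\set{z\le1/2}$. By a \emph{disc} we mean any smoothly embedded closed disc.

Let $G(\Sph)$ be the group of area- and orientation-preserving homeomorphisms of $\Sph$ with the $C^0$-topology. Those supported in the interior of $\Disc$ form the subgroup $G(\Disc)$.

A \emph{Hamiltonian} is a smooth function $H$ on $[0,1]\times\Sph$, and $\norm H$ is its supremum norm. Its flow $\phi_H^t$ is generated by the vector field with $\omega(X_{H_t},\cdot)=\d H_t$. Hamiltonians form a group under
\begin{displaymath}
(H\#K)_t=H_t+K_t\circ(\phi^t_H)^{-1},
\end{displaymath}
and $H\#K$ generates $\phi_H^t\phi_K^t$. We call $H$ \emph{normalised} if $\int H_t\,\omega=0$ for all $t$. The maps $\phi_H^1$ form the group $\Ham(\Sph)$. It has fundamental group $\Z/2$ and is dense in $G(\Sph)$, see \cite[Section 1.1]{EPP12} for the density.

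\begin{definition}[\cite{OM07}]
Let $\Sigma$ be $\Sph$ or $\Disc$. A map $\varphi\in G(\Sigma)$ belongs to $\Hameo(\Sigma)$ if there are Hamiltonians $K_r$, supported in one compact subset of the interior of $\Sigma$, which form a Cauchy sequence for the Hofer norm $\int_0^1(\max K_t-\min K_t)\,\d t$ and whose flows converge uniformly to an isotopy ending at $\varphi$.
\end{definition}
For $\Sigma=\Disc$, the number $\Cal(\varphi)=\lim_r\int_0^1\!\int K_r\,\omega\,\d t$ depends only on $\varphi$ \cite[Theorem 1.4]{CHMSSa}.

\begin{definition}
A real function $q$ on a group is a \emph{quasimorphism} of defect at most $D$ if $|q(gh)-q(g)-q(h)|\le D$ for all $g,h$. It is \emph{homogeneous} if $q(g^m)=mq(g)$ for all $g$ and all $m\in\Z$.
\end{definition}
We use some standard facts, see \cite{Cal09}. The \emph{homogenisation} $\bar q(g)=\lim_m q(g^m)/m$ is homogeneous and satisfies $|\bar q-q|\le D$, so its defect is at most $4D$. A homogeneous quasimorphism of defect at most $D$ is additive on commuting elements, and its absolute value on a product of $m$ commutators is at most $(2m-1)D$.

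\begin{definition}
For $n\ge2$, an \emph{$n$-link} is a family of $n-1$ disjoint smooth circles which cut $\Sph$ into $n$ pieces of area $1/n$.
\end{definition}
The parallels $\set{z=j/n}$, $0<j<n$, are an example. Every disc of area less than $1/n$ is disjoint from some $n$-link.

It is convenient to write $\lambda_n=(n-1)\mu_{n-1}$, where $\mu_k$ is the homogenised link spectral invariant of \cite{CHMSSa}. Floer theory enters only through the following properties.
\begin{theorem}[{\cite[Theorems 7.6 and 7.7]{CHMSSa}, \cite[Section 2.2]{CHMSSb}}]\label{th:link}
For $n\ge2$, the real function $\lambda_n$ on Hamiltonians satisfies:
\begin{enumerate}
\item $|\lambda_n(H)|\le(n-1)\norm H$, and $\lambda_n(H+c)=\lambda_n(H)+(n-1)\int_0^1c\,\d t$ for functions $c$ of time.
\item For normalised $H$, the number $\lambda_n(H)$ depends only on $\phi_H^1$. This defines a homogeneous quasimorphism $\lambda_n$ on $\Ham(\Sph)$ of defect at most $2$.
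\item If $H_t$ has the constant value $h_j(t)$ on the $j$-th circle of an $n$-link, for all $j$ and $t$, then $\lambda_n(H)=\sum_j\int_0^1h_j\,\d t$.
\item The quasimorphism $f_{n-1}=\frac1{n-1}\lambda_n-\lambda_2$ extends continuously to $G(\Sph)$.
\end{enumerate}
\end{theorem}
The equator is a $2$-link. Hence, for $H$ supported in the interior of $\Disc$,
\begin{equation}\label{eq:flambda}
(n-1)f_{n-1}(\phi_H^1)=\lambda_n(H).
\end{equation}
We also need the continuity criterion of \textsc{Entov, Polterovich and Py}.
\begin{theorem}[{\cite[Theorem 1.7 and Proposition 1.4]{EPP12}}]\label{th:EPP}
Let $q$ be a homogeneous quasimorphism on $\Ham(\Sph)$. Suppose there is $a>0$ such that $q(\phi_H^1)=0$ whenever $H$ is supported in a disc of area less than $a$. Then $q$ extends to a continuous homogeneous quasimorphism on $G(\Sph)$.
\end{theorem}

\section{Rotation numbers in Pontryagin spaces}
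Let $\Pi=\Theta\oplus\Pi_-$ be an orthogonal sum of complex Hilbert spaces with $1\le p=\dim\Theta<\infty$, and let $P$ be the projection onto $\Theta$. Sesquilinear forms are linear in the first argument. With $J=2P-1$ and $[v,w]=\langle Jv,w\rangle$, the space $\Pi$ is a \emph{Pontryagin space} of positive index $p$. We have
\begin{equation}\label{eq:norm}
\norm v^2=2\norm{Pv}^2-[v,v],\qquad Pv=\sum_l[v,\theta_l]\theta_l
\end{equation}
for any orthonormal basis $(\theta_l)$ of $\Theta$.

Let $U(\Pi)$ be the group of bounded invertible operators preserving $[\cdot,\cdot]$. For $S\in U(\Pi)$ consider the blocks $a(S)\colon\Theta\to\Theta$, $b(S)\colon\Pi_-\to\Theta$ and $c(S)\colon\Theta\to\Pi_-$. The relations $S^*JS=J=SJS^*$ give $a^*a-c^*c=1=aa^*-bb^*$. Since $p$ is finite, $a$ is invertible and
\begin{equation}\label{eq:contraction}
\norm{a^{-1}b}<1,\qquad\norm{ca^{-1}}<1.
\end{equation}

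\begin{proposition}\label{prop:strong}
Let $V\subseteq\Pi$ be a dense subspace containing $\Theta$.
\begin{enumerate}
\item Every linear bijection of $V$ preserving $[\cdot,\cdot]$ extends to an element of $U(\Pi)$.
\item If $S_r,S\in U(\Pi)$ and $[S_rv,w]\to[Sv,w]$ for all $v,w\in V$, then $S_r\to S$ strongly.
\end{enumerate}
\end{proposition}
\begin{proof}
1. For such a bijection $S$, the map $v\mapsto PSv=\sum_l[v,S^{-1}\theta_l]\theta_l$ is bounded. By \eqref{eq:norm},
\begin{equation}\label{eq:opnorm}
\norm S^2\le2\norm{PS}^2+1 .
\end{equation}
The same holds for $S^{-1}$.

2. For $v\in V$, \eqref{eq:norm} gives $PS_rv\to PSv$ and then $\norm{S_rv}\to\norm{Sv}$. By density of $V$, the bounded sequence $S_rv$ converges weakly to $Sv$. So it converges in norm. Moreover $\norm{PS_r}^2=\norm{aa^*+bb^*}\le2\norm{a}^2$ for the blocks of $S_r$, and $a(S_r)\to a(S)$. By \eqref{eq:opnorm} the $S_r$ are uniformly bounded, and the claim follows.
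\end{proof}

A \emph{path} is a strongly continuous family $\mathbf S=(S_t)_{0\le t\le1}$ in $U(\Pi)$ with $S_0=1$. Paths form a group under pointwise multiplication; continuity of $S_t^{-1}$ follows from Proposition \ref{prop:strong}. For a continuous function $u\colon[0,1]\to\mathbb C\setminus\set0$, let $\mathrm{wind}(u)$ be the increment of its argument divided by $2\pi$. We put
\begin{displaymath}
\tau(\mathbf S)=\mathrm{wind}\bigl(\det a(S_t)\bigr).
\end{displaymath}

\begin{proposition}\label{prop:rot}
The function $\tau$ is a quasimorphism. Its homogenisation $\rot$ has defect at most $p$ and satisfies:
\begin{enumerate}
\item $\rot$ is invariant under strongly continuous homotopies with fixed ends.
\item If all $S_t$ preserve a $p$-dimensional subspace $E$ on which $[v,v]\ge0$, then $\rot(\mathbf S)=\mathrm{wind}(\det S_t|_E)$.
\item If the endpoints of paths $\mathbf S^{r}$ converge strongly to the endpoint of a path $\mathbf S$, then $\rot(\mathbf S^{r})\to\rot(\mathbf S)$ in $\R/\Z$.
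\end{enumerate}
\end{proposition}
\begin{proof}
If $X$ is an operator on $\Theta$ with $\norm X<1$, the eigenvalues of $1+X$ have arguments in $(-\pi/2,\pi/2)$. The sum of these arguments is a continuous argument of $\det(1+X)$. We denote it by $2\pi\sigma(1+X)$, so that $|\sigma|\le p/4$.

By \eqref{eq:contraction} this applies to
\begin{displaymath}
a(S)^{-1}a(ST)a(T)^{-1}=1+a(S)^{-1}b(S)\,c(T)a(T)^{-1}.
\end{displaymath}
Write $\gamma(S,T)$ for the value of $\sigma$ on this operator. Then
\begin{equation}\label{eq:cocycle}
\tau(\mathbf{ST})=\tau(\mathbf S)+\tau(\mathbf T)+\gamma(S_1,T_1).
\end{equation}
So $\tau$ has defect at most $p/4$, and $\rot$ has defect at most $p$. Statement 1 holds for $\tau$, hence for $\rot$.

2. The projection $P$ is injective on $E$. Thus $E$ is the graph of an operator $K\colon\Theta\to\Pi_-$, and $\norm K\le1$. Under $P|_E$, the restriction $S_t|_E$ corresponds to $a+bK=a(1+a^{-1}bK)$, with the blocks of $S_t$. Therefore $\tau(\mathbf S)$ and $\mathrm{wind}(\det S_t|_E)$ differ by at most $p/4$. Apply this to the powers of $\mathbf S$ and pass to the limit.

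3. By \eqref{eq:cocycle}, every path satisfies, for every $m\ge1$,
\begin{displaymath}
\Bigl|\rot(\mathbf S)-\tau(\mathbf S)-\frac1m\sum_{j=1}^{m-1}\gamma(S_1^j,S_1)\Bigr|\le\frac p{4m}.
\end{displaymath}
The class of $\tau(\mathbf S)$ in $\R/\Z$ and the numbers $\gamma(S_1^j,S_1)$ are continuous functions of the matrices $a(S_1),\dots,a(S_1^m)$. A strongly convergent sequence is bounded, so its powers converge strongly as well. We let first $r$ and then $m$ tend to infinity.
\end{proof}

\section{From closed forms to quasimorphisms}
Fix $n\ge2$. Let $L$ be a Hermitian line bundle on $\Sph$ with a unitary connection $\nabla$ of curvature $\nabla^2=-2\pi\ii n\omega$. It has degree $n$. For smooth $L$-valued $1$-forms put
\begin{displaymath}
[\alpha,\beta]=\ii\int_{\Sph}\alpha\wedge\bar\beta ,
\end{displaymath}
where the integrand is computed in any local unitary trivialisation. Let $V$ be the space of smooth $L$-valued $1$-forms with $\nabla\alpha=0$.

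We use the standard complex structure of $\Sph$. The form $[\cdot,\cdot]$ is positive definite on forms of type $(1,0)$ and negative definite on forms of type $(0,1)$, and the two types are orthogonal. Let $\Theta\subseteq V$ be the subspace of forms of type $(1,0)$. These are the holomorphic sections of the tensor product of $L$ with the canonical bundle. That product has degree $n-2$, so $\dim\Theta=n-1$.

\begin{proposition}
The form $[\cdot,\cdot]$ is negative definite on the orthogonal complement of $\Theta$ in $V$.
\end{proposition}
\begin{proof}
For a section $s$ of $L$ and any $L$-valued $1$-form $\alpha$, Stokes' theorem gives $[\alpha,\nabla s]=\ii\int\bar s\,\nabla\alpha$. Hence $\alpha\in V$ if and only if $\alpha$ is orthogonal to all $\nabla s$, and
\begin{displaymath}
[\nabla s,\nabla s]=2\pi n\int|s|^2\omega .
\end{displaymath}
In particular, among the forms of type $(1,0)$, the space $\Theta$ is the $L^2$-orthogonal complement of the image of the elliptic operator $\nabla^{1,0}$.

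Let $\alpha\in V$ be orthogonal to $\Theta$. Then $\alpha^{1,0}=\nabla^{1,0}s$ for a smooth section $s$, and $\beta=\alpha-\nabla s$ has type $(0,1)$. As $[\alpha,\nabla s]=0$, we get
\begin{displaymath}
[\alpha,\alpha]=[\beta,\beta]-2\pi n\int|s|^2\omega\le0 .
\end{displaymath}
Equality forces $\beta=0$ and $s=0$, so $\alpha=0$.
\end{proof}
Completing this complement with respect to $-[\cdot,\cdot]$, we obtain a Pontryagin space $\Pi\supseteq V$ of positive index $p=n-1$.

Certain circles define vectors in $\Pi$. Let $C$ be an oriented smooth circle which bounds a disc with area in $\frac1n\Z$. The holonomy along $C$ is trivial, so we may choose a parallel unit section $s$ along $C$. Put
\begin{displaymath}
\ell_C(\alpha)=\int_C\alpha\,\bar s .
\end{displaymath}
Near $C$ take coordinates $x\in\R/\Z$ and $y$ with $\omega=\d x\wedge\d y$ and $C=\set{y=0}$, oriented by $x$. On such an annulus there is a unitary trivialisation with $s=1$ and
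\begin{equation}\label{eq:model}
\nabla=\d+2\pi\ii ny\,\d x,
\end{equation}
since both sides have the same curvature and the same holonomy along $C$. Choose an even smooth function $k\ge0$ of integral $1$ with support in $(-1,1)$. For small $\eps>0$ define
\begin{equation}\label{eq:eta}
k_\eps(y)=\frac1\eps k\Bigl(\frac y\eps\Bigr),\qquad
r_\eps(y)=2\pi\ii n\int_{-\infty}^yt\,k_\eps(t)\,\d t,\qquad
\eta_\eps=r_\eps\,\d x+k_\eps\,\d y .
\end{equation}
As $k$ is even, $\eta_\eps$ is supported in $\set{|y|\le\eps}$. Further $r_\eps=O(\eps)$ and $r_\eps(0)\ne0$. Finally $\nabla\eta_\eps=(2\pi\ii nyk_\eps-r_\eps')\,\d x\wedge\d y=0$, so $\eta_\eps\in V$.

\begin{proposition}\label{prop:delta}
As $\eps\to0$, the forms $\ii\eta_\eps$ converge weakly to a vector $\delta_C\in\Pi$ with $[\delta_C,\delta_C]=0$ and $[\alpha,\delta_C]=\ell_C(\alpha)$ for $\alpha\in V$. The vectors of disjoint circles are orthogonal and linearly independent.
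\end{proposition}
\begin{proof}
For $\alpha=\alpha_1\d x+\alpha_2\d y$ we have
\begin{displaymath}
[\alpha,\ii\eta_\eps]=\iint(\alpha_1k_\eps-\alpha_2\bar r_\eps)\,\d x\,\d y\longrightarrow\ell_C(\alpha),
\end{displaymath}
and $[\eta_\eps,\eta_\eps]=O(\eps)$. By \eqref{eq:norm}, $\eta_\eps$ is bounded in $\Pi$. This gives the weak limit. Then $[\delta_C,\delta_C]=\lim\ii\,\ell_C(\eta_\eps)=\lim\ii\,r_\eps(0)=0$.

If $C'$ is disjoint from $C$, then $\ell_{C'}(\eta_\eps)=0$ for small $\eps$, while $\ell_C(\eta_\eps)\ne0$. This gives orthogonality and linear independence.
\end{proof}

Now we let Hamiltonians act. The prequantum lift \cite{Kos70} of $\phi_H^t$ is the bundle automorphism $\hat\phi_H^t$ of $L$ which, on the fibre over a point $q$, is parallel transport along the trajectory of $q$ multiplied by
\begin{equation}\label{eq:lift}
\exp\Bigl(2\pi\ii n\int_0^tH_{t'}(\phi_H^{t'}(q))\,\d t'\Bigr).
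\end{equation}
It preserves the metric and the connection, and $\hat\phi^t_{H\#K}=\hat\phi_H^t\hat\phi_K^t$. So the push-forward of forms by $\hat\phi_H^t$ preserves $V$ and $[\cdot,\cdot]$. By Proposition \ref{prop:strong} it defines a path $\rho(H)=(\rho_t(H))_t$, and $\rho$ is a homomorphism.

\begin{definition}
We set $\nu_n(H)=\frac1n\rot(\rho(H))$.
\end{definition}

\begin{proposition}\label{prop:nu}
For $n\ge2$ the following hold.
\begin{enumerate}
\item $\nu_n(H+c)=\nu_n(H)+(n-1)\int_0^1c\,\d t$ for functions $c$ of time.
\item For normalised $H$, the number $\nu_n(H)$ depends only on $\phi_H^1$. This defines a homogeneous quasimorphism $\nu_n$ on $\Ham(\Sph)$ of defect at most $1$.
\item If $H_t$ has the constant value $h_j(t)$ on the $j$-th circle $C_j$ of an $n$-link, for all $j$ and $t$, then $\nu_n(H)=\sum_j\int_0^1h_j\,\d t$.
\end{enumerate}
\end{proposition}
\begin{proof}
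1. Adding $c$ multiplies $\rho_t(H)$ by the scalar $\exp(2\pi\ii n\int_0^tc)$.

2. Let $H^s$ be a smooth family of normalised Hamiltonians with the same time-one map. We recall why $\hat\phi^1_{H^s}$ is constant in $s$. The $s$-derivative of $\hat\phi^t_{H^s}$ is an infinitesimal automorphism of $(L,\nabla)$. It is thus the prequantum lift associated with a function $K^s_t$, and $K^s_0=0$. Up to sign, $\partial_sH-\partial_tK$ is the Poisson bracket of $H$ and $K$, which has integral zero. Hence $\int K_t^s\,\omega=0$ for all $t$. The function $K_1^s$ is constant on $\Sph$, so it vanishes, as required.

By Proposition \ref{prop:rot}, $\nu_n$ therefore defines a homogeneous quasimorphism of defect at most $(n-1)/n$ on the universal cover of $\Ham(\Sph)$. The fundamental group is finite and central. So $\nu_n$ is constant on its cosets.

3. The flow preserves each $C_j$. By \eqref{eq:lift}, its lift multiplies a parallel section along $C_j$ by $u_j(t)=\exp(2\pi\ii n\int_0^th_j)$. Thus $\ell_{C_j}\circ\rho_t(H)=u_j(t)\ell_{C_j}$, which means $\rho_t(H)\delta_{C_j}=u_j(t)\delta_{C_j}$. By Proposition \ref{prop:delta}, the $\delta_{C_j}$ span a space of dimension $p$ on which the form vanishes. Part 2 of Proposition \ref{prop:rot} gives the formula.
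\end{proof}

\begin{corollary}\label{cor:Delta}
The difference $\Delta_n=\nu_n-\lambda_n$ extends to a continuous homogeneous quasimorphism on $G(\Sph)$ of defect at most $3$. We have $\Delta_n(\phi_H^1)=0$ if $H$ is supported in a disc of area less than $1/n$, and also if $H$ is a function of $z$. The map
\begin{displaymath}
\Delta\colon G(\Sph)\to\R^{\set{2,3,\dots}}/\ell^\infty,\qquad\varphi\mapsto(\Delta_n(\varphi))_{n\ge2},
\end{displaymath}
is a group homomorphism.
\end{corollary}
\begin{proof}
By the two shift formulas, $\Delta_n(\phi_H^1)=\nu_n(H)-\lambda_n(H)$ for every $H$. In both cases mentioned, $H$ is constant on each circle of some $n$-link, so this difference is zero. Theorem \ref{th:EPP} gives the extension, and the bound on the defect persists by continuity. Since this bound does not depend on $n$, the map $\Delta$ is a homomorphism.
\end{proof}

\section{Products of thin twists}
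Let $n\ge3$ and let $D$ be a disc of area $2/n$. Take symplectic polar coordinates on $D$: an angle $x\in\R/\Z$ and a radial coordinate $y\in[-1/n,1/n]$, with $\omega=\d x\wedge\d y$ and with the centre at $y=-1/n$. The circle $C=\set{y=0}$ encloses the area $1/n$. We use the trivialisation \eqref{eq:model} on the whole annulus $\set{|y|<1/n}$ and write $\delta=\delta_C$.

Fix a smooth function $h$ with $h(y)=y$ for $y\le-1$ and $h(y)=0$ for $y\ge0$. For $0<\eps<1/n$ let
\begin{displaymath}
H^\eps=\eps\,h(y/\eps)\quad\mbox{on }D,\qquad H^\eps=0\quad\mbox{outside }D .
\end{displaymath}
This is a smooth function on $\Sph$. Its time-one map $\vartheta_\eps$ is a Dehn twist in the annulus $\set{-\eps\le y\le0}$. Since $H^\eps$ vanishes on an $n$-link containing $C$,
\begin{equation}\label{eq:twistzero}
\nu_n(H^\eps)=0 .
\end{equation}
For any $\xi\in\Pi$ with $[\xi,\xi]=0$, the \emph{transvection} $T_\xi v=v-\ii[v,\xi]\xi$ belongs to $U(\Pi)$.

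\begin{proposition}\label{prop:PL}
As $\eps\to0$, the operators $\rho_1(H^\eps)$ converge strongly to $T_\delta$.
\end{proposition}
\begin{proof}
Put $u(y)=h'(y/\eps)$, so that $\vartheta_\eps(x,y)=(x+u(y),y)$. By \eqref{eq:model} and \eqref{eq:lift}, the lift multiplies the fibre coordinate by
\begin{displaymath}
\Phi(y)=\exp\bigl(2\pi\ii n(\eps h(y/\eps)-yu(y))\bigr).
\end{displaymath}
Outside $\set{-\eps\le y\le0}$ the lift is the identity, and inside $\Phi=1+O(\eps)$. The push-forward of $\alpha=\alpha_1\d x+\alpha_2\d y$ is
\begin{displaymath}
\Phi\cdot\bigl(\alpha_1(x-u,y)(\d x-u'\d y)+\alpha_2(x-u,y)\,\d y\bigr).
\end{displaymath}
All coefficients except $u'$ stay bounded, and $\int|u'|\,\d y$ does not depend on $\eps$. So for $\alpha,\beta\in V$,
\begin{displaymath}
[\rho_1(H^\eps)\alpha-\alpha,\beta]
=\ii\iint u'(y)\,\alpha_1(x-u(y),0)\,\overline{\beta_1(x,0)}\,\d x\,\d y+O(\eps).
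\end{displaymath}
The function $u$ runs from $1$ to $0$, and $\alpha_1$ has period $1$ in $x$. Hence the main term equals
\begin{displaymath}
-\ii\,\ell_C(\alpha)\overline{\ell_C(\beta)}=-\ii[\alpha,\delta][\delta,\beta]=[T_\delta\alpha-\alpha,\beta].
\end{displaymath}
Proposition \ref{prop:strong} concludes the proof.
\end{proof}

\begin{proposition}\label{prop:quarter}
Let $\xi,\xi'\in\Pi$ satisfy $[\xi,\xi]=[\xi',\xi']=0$ and $|[\xi',\xi]|^2=2$. Then $T_\xi T_{\xi'}$ is the endpoint of a path with $\rot=\pm1/4$.
\end{proposition}
\begin{proof}
The plane $Y$ spanned by $\xi,\xi'$ has signature $(1,1)$. Thus $\Pi=Y\oplus Y^\perp$ with respect to $[\cdot,\cdot]$, and $Y^\perp$ contains a positive definite subspace $E_0$ of dimension $p-1$. The product $T_\xi T_{\xi'}$ is the identity on $Y^\perp$. With $\kappa=[\xi',\xi]$, its matrix on $Y$ is
\begin{displaymath}
\begin{pmatrix}1&-\ii\kappa\\0&1\end{pmatrix}
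\begin{pmatrix}1&0\\-\ii\bar\kappa&1\end{pmatrix}.
\end{displaymath}
It has determinant $1$ and trace $2-|\kappa|^2=0$. So it has eigenvectors $v_\pm$ with eigenvalues $\pm\ii$. They are orthogonal because the form is preserved. Therefore one of them, say $v$, has $[v,v]>0$.

Let $S_t$ multiply $v_\pm$ by $\e^{\pm\ii\pi t/2}$ and fix $Y^\perp$. This path preserves $\mathbb Cv\oplus E_0$, and part 2 of Proposition \ref{prop:rot} applies.
\end{proof}

The pairing required here can be produced by an arbitrarily small Hamiltonian. This yields the building blocks of our examples. It will matter that the number $m$ of commutators is independent of the size $\zeta$ of the Hamiltonian.

\begin{proposition}\label{prop:block}
For all $m\ge1$ and $\zeta>0$ there is a normalised Hamiltonian $H$, supported in the interior of $D$, such that $\phi_H^1$ is a product of $m$ commutators in $\Ham(\Sph)$ and
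\begin{displaymath}
\norm H\le\zeta,\qquad|\nu_n(H)|\ge\frac m{5n}-1 .
\end{displaymath}
\end{proposition}
\begin{proof}
Choose an integer $M\ge m/\zeta$ and put
\begin{displaymath}
A=\frac Mn\arcsin\frac1{\sqrt2\,M}\le\frac\pi{4n}.
\end{displaymath}
Let $\chi$ be smooth with values in $[0,1]$, supported in $(-1/n,1/n)$ and equal to $1$ on $[-A,A]$. Define
\begin{displaymath}
F(x,y)=\frac A{2\pi M}\cos(2\pi Mx)\,\chi(y),\qquad g=\phi_F^1 .
\end{displaymath}
Then $F$ is normalised and $2m\norm F\le\zeta$. The circle $C'=g(C)$ is the graph of $y(x)=A\sin(2\pi Mx)$.

Let $\delta'=\rho_1(F)\delta$. This vector represents $\ell_{C'}$. Up to a constant phase, the parallel unit section along $C'$ is $\exp(-2\pi\ii n\int_0^xy)$. By Proposition \ref{prop:delta} and \eqref{eq:eta},
\begin{displaymath}
|[\delta,\delta']|=\lim_{\eps\to0}|\ell_{C'}(\eta_\eps)|
=\Bigl|\sum_{x:\,y(x)=0}\mathrm{sgn}\,y'(x)\,\exp\Bigl(2\pi\ii n\int_0^xy\Bigr)\Bigr| .
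\end{displaymath}
There are $M$ zeros with $y'>0$, where the integral is $0$, and $M$ zeros with $y'<0$, where it is $A/(\pi M)$. So
\begin{displaymath}
|[\delta,\delta']|=M\bigl|1-\e^{2\ii nA/M}\bigr|=2M\sin\frac{nA}M=\sqrt2 .
\end{displaymath}

The Hamiltonian $K^\eps=H^\eps\#(H^\eps\circ g^{-1})$ generates $w=\vartheta_\eps g\vartheta_\eps g^{-1}$. By Proposition \ref{prop:PL},
\begin{displaymath}
\rho_1(K^\eps)=\rho_1(H^\eps)\,\rho_1(F)\rho_1(H^\eps)\rho_1(F)^{-1}\longrightarrow T_\delta T_{\delta'}
\end{displaymath}
strongly. Proposition \ref{prop:quarter} and part 3 of Proposition \ref{prop:rot} show that $n\nu_n(K^\eps)\to\pm1/4$ in $\R/\Z$. Fix $\eps$ with $|\nu_n(K^\eps)|\ge1/(5n)$ and write $\vartheta=\vartheta_\eps$.

The mean of $K^\eps_t$ is twice that of $H^\eps$. So \eqref{eq:twistzero} and the shift formula give $\nu_n(w)-2\nu_n(\vartheta)=\nu_n(K^\eps)$. Since $\nu_n$ is homogeneous of defect at most $1$, the map $\psi=w^m\vartheta^{-2m}$ satisfies
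\begin{displaymath}
|\nu_n(\psi)|\ge\frac m{5n}-1 .
\end{displaymath}
On the other hand, with the factors ordered from left to right,
\begin{displaymath}
\psi=\prod_{j=0}^{m-1}\vartheta^{2j+1}\,(g\vartheta g^{-1}\vartheta^{-1})\,\vartheta^{-2j-1}.
\end{displaymath}
This is a product of $m$ commutators. It is also a product of $2m$ conjugates of $g^{\pm1}$ by powers of $\vartheta$. Each of these is generated by a function $\pm F\circ\vartheta^{-l}$, which is normalised and supported in the interior of $D$. We take for $H$ the $\#$-product of these $2m$ functions.
\end{proof}

\section{Twists with prescribed link invariants}
For a function $h$ on $[0,1]$ put
\begin{displaymath}
R_m(h)=\sum_{j=1}^{m-1}h(j/m).
\end{displaymath}
If $h$ is smooth, then $\lambda_m(h\circ z)=R_m(h)$ by Theorem \ref{th:link}. We want to prescribe all these sums. To stay inside $\Hameo$, the function $h$ should be continuous at $0$. So the correction of the $n$-th sum is spread over many fractions with denominator $n$. (Continuous functions with vanishing Riemann sums were studied by \textsc{Besicovitch} \cite{Bes61}.)

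For $n\ge3$, let $J_n$ consist of $1$ and of all primes $j\le n^{3/4}/3$ which do not divide $n$. At most $\log_2n$ primes divide $n$. So Chebyshev's estimate gives a constant $c>0$ with
\begin{equation}\label{eq:cheb}
|J_n|\ge c\,n^{3/4}/\log n .
\end{equation}
The fractions $j/n$ with $n\ge3$ and $j\in J_n$ are reduced, hence distinct. They lie in $(0,1/3]$ and tend to $0$ as $n\to\infty$. We fix pairwise disjoint closed intervals $I_{n,j}\subset(0,1/2)$, centred at $j/n$ and of positive length at most $1/n$. These accumulate only at $0$.

\begin{proposition}\label{prop:interpolation}
Let $(s_m)_{m\ge2}$ be real numbers with $s_2=0$ and $|s_m|\le m^{1/8}$. There are smooth functions $h_n$, $n\ge3$, supported in $\bigcup_{j\in J_n}I_{n,j}$, such that $\int h_n=0$, $\sup|h_n|\to0$ and
\begin{displaymath}
R_m\Bigl(\sum_{n=3}^rh_n\Bigr)=s_m\qquad(2\le m\le r).
\end{displaymath}
\end{proposition}
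\begin{proof}
Fix a smooth function $\beta$ supported in $(-1,1)$ with $\beta(0)=1$ and $\int\beta=0$. Let $v=\int|\beta'|$. We take $h_n=b_ne_n$, where $b_n\in\R$ and
\begin{displaymath}
e_n(z)=\frac1{|J_n|}\sum_{j\in J_n}\beta\bigl(nL_n(z-j/n)\bigr).
\end{displaymath}
Here $L_n\ge n$ is so large that the $j$-th summand is supported in $I_{n,j}$.

A smooth function $u$ supported in $(0,1)$ satisfies $|R_m(u)-m\int u|\le\int|u'|$. Moreover, a fraction with denominator $m$ either equals $j/n$ or has distance at least $1/(mn)$ from it, and equality occurs for some numerator exactly if $n\mid m$. Hence
\begin{equation}\label{eq:sums}
|R_m(e_n)|\le v\quad\mbox{for all }m,\qquad\quad R_m(e_n)=1_{n\mid m}\quad\mbox{for }m\le L_n .
\end{equation}

We choose the parameters recursively. First put
\begin{displaymath}
b_n=s_n-\sum_{3\le l<n}b_lR_n(e_l),
\end{displaymath}
and then take $L_n$ so large that in addition $(1+v)|b_n|\le2^{-n}L_n^{1/8}$. By \eqref{eq:sums}, $R_m(e_m)=1$ and $R_m(e_n)=0$ for $n>m$. This gives the required sums.

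It remains to bound $b_n$. Set $b_1=b_2=s_1=0$. For all $m\ge1$,
\begin{displaymath}
\sum_{l\mid m}b_l=s_m-\sum_{3\le l\le m}b_l\bigl(R_m(e_l)-1_{l\mid m}\bigr).
\end{displaymath}
A term of the last sum vanishes unless $m>L_l$, and then its absolute value is at most $(1+v)|b_l|\le2^{-l}m^{1/8}$. Thus $|\sum_{l\mid m}b_l|\le2m^{1/8}$. Since $n$ has at most $2\sqrt n$ divisors, M\"obius inversion gives $|b_n|\le4n^{5/8}$. The summands of $e_n$ have disjoint supports. So \eqref{eq:cheb} yields $\sup|h_n|=O(n^{-1/8}\log n)$.
\end{proof}

\section{The link invariants do not detect the commutator subgroup}
Recall the set $\mathcal Z$ from \eqref{eq:Z}. We can now prove the main result.

\begin{theorem}\label{th:main}
There are homeomorphisms $\varphi_t\in\mathcal Z$, $t\in\R$, smooth away from the pole $o$, such that the vectors $\Delta(\varphi_t)$ are linearly independent over $\R$. In particular, no $\varphi_t$ is a product of commutators in $G(\Sph)$, and there is a homomorphism $G(\Sph)\to\R$ which maps $\mathcal Z$ onto $\R$.
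\end{theorem}
\begin{proof}
\emph{The blocks.} The intervals $I_{n,j}$ leave open gaps arbitrarily close to $0$. So we can choose pairwise disjoint discs $D_1,D_2,\dots$ in the interior of $\Disc$ which converge to $o$ and avoid both $o$ and all annuli $z^{-1}(I_{n,j})$. Shrinking them, we arrange that $D_i$ has area $2/n_i$, with integers $n_i\ge3$ and $n_{i+1}>2n_i$.

We construct normalised Hamiltonians $H^i$ supported in $D_i$, with time-one maps $\psi_i$, by recursion. Given $\psi_1,\dots,\psi_{i-1}$, let $B_i=\sum_{l<i}|\Delta_{n_i}(\psi_l)|$. Choose first an integer $m_i$ and then $\zeta_i>0$ with
\begin{displaymath}
\frac{m_i}{5n_i}-2\ge i(1+B_i),\qquad n_i\zeta_i\le1,\qquad\zeta_i^{1/8}(4m_i)^{7/8}\le2^{-i}.
\end{displaymath}
Let $H^i$ be given by Proposition \ref{prop:block} for the data $n_i$, $D_i$, $m_i$, $\zeta_i$. Theorem \ref{th:link} gives $|\lambda_{n_i}(H^i)|\le1$. For $l>i$, the disc $D_l$ has area less than $1/n_i$. Therefore
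\begin{equation}\label{eq:large}
|\Delta_{n_i}(\psi_i)|\ge i(1+B_i),\qquad\Delta_{n_i}(\psi_l)=0\quad(l>i).
\end{equation}
Further, $\psi_i$ is a product of $m_i$ commutators, and $\lambda_m$ has defect at most $2$. So for every $m\ge2$,
\begin{equation}\label{eq:small}
|\lambda_m(H^i)|\le\min(m\zeta_i,4m_i)\le(m\zeta_i)^{1/8}(4m_i)^{7/8}\le2^{-i}m^{1/8}.
\end{equation}

\emph{The correction.} Let $X$ be a set of positive integers, and put $s_m=-\sum_{i\in X}\lambda_m(H^i)$. We have $|s_m|\le m^{1/8}$ by \eqref{eq:small}, and $s_2=0$ because all $H^i$ vanish on the equator. With the functions $h_n$ of Proposition \ref{prop:interpolation}, define
\begin{displaymath}
K_r=\sum_{i\in X,\ i\le r}H^i+\sum_{n=3}^rh_n\circ z .
\end{displaymath}
The summands are normalised and have pairwise disjoint supports. These supports lie in one compact subset of the interior of $\Disc$ and converge to $o$. The supremum norms of the summands tend to $0$. Hence $K_r$ converges uniformly. Each summand moves points only within its own support, so the flows of the $K_r$ converge uniformly to an isotopy which is smooth away from $o$. Its endpoint $\varphi_X$ lies in $\Hameo(\Disc)$, and $\Cal(\varphi_X)=0$.

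The time-one maps of the summands commute. So for $r\ge m$,
\begin{displaymath}
\lambda_m(K_r)=\sum_{i\in X,\ i\le r}\lambda_m(H^i)+s_m ,
\end{displaymath}
which tends to $0$ as $r\to\infty$. By \eqref{eq:flambda} and the continuity of $f_{m-1}$, we get $f_{m-1}(\varphi_X)=0$ for all $m\ge2$. Thus $\varphi_X\in\mathcal Z$.

\emph{Independence.} By Corollary \ref{cor:Delta}, the twists generated by the $h_n\circ z$ do not contribute to $\Delta_{n_i}$. Continuity and \eqref{eq:large} give
\begin{equation}\label{eq:value}
\Delta_{n_i}(\varphi_X)=\sum_{l\in X,\ l\le i}\Delta_{n_i}(\psi_l).
\end{equation}
Take infinite sets $X_t$, $t\in\R$, any two of which have finite intersection. For instance, enumerate the rationals and let $X_t$ index a sequence of distinct rationals converging to $t$. Put $\varphi_t=\varphi_{X_t}$.

Consider distinct $t_1,\dots,t_k$ and real numbers $c_1,\dots,c_k$ with $c_1\ne0$. Infinitely many $i\in X_{t_1}$ lie in none of $X_{t_2},\dots,X_{t_k}$. For these $i$, \eqref{eq:large} and \eqref{eq:value} show
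\begin{displaymath}
\Bigl|\sum_{j=1}^kc_j\Delta_{n_i}(\varphi_{t_j})\Bigr|\ge|c_1|\,i\,(1+B_i)-B_i\sum_{j=1}^k|c_j| .
\end{displaymath}
The right side tends to infinity with $i$. So $\sum_jc_j\Delta(\varphi_{t_j})\ne0$, which proves the linear independence.

The homomorphism $\Delta$ has an abelian target and thus vanishes on commutators. Finally, choose a linear functional $\Lambda$ with $\Lambda(\Delta(\varphi_t))=t$ for all $t$. Then $\Lambda\circ\Delta$ maps $\mathcal Z$ onto $\R$.
\end{proof}

\begin{corollary}\label{cor:main}
Let $\Sigma$ be $\Disc$ or $\Sph$. Then
\begin{displaymath}
[G(\Sigma),G(\Sigma)]\subsetneq N(\Sigma),
\end{displaymath}
and the quotient $N(\Sigma)/[G(\Sigma),G(\Sigma)]$ surjects onto $\R$. In particular, $N(\Sigma)$ is neither perfect nor simple.
\end{corollary}
\begin{proof}
Both groups $N(\Sigma)$ contain $\mathcal Z$. We restrict the homomorphism of Theorem \ref{th:main} to $N(\Sigma)$. It is surjective, and its kernel contains the nontrivial group $[G(\Sigma),G(\Sigma)]$.
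\end{proof}

\begin{remark}
Corollary \ref{cor:main} settles both cases of the question in \cite[Section 1.6]{CHMSSb}. The axiom of choice is used only to obtain the functional $\Lambda$. The homomorphism $\Delta$ is explicit, and it already shows that the inclusions are proper.
\end{remark}

\begin{remark}
We have not obtained the geometric characterisation of $[G,G]$ which is asked for in \cite[Section 1.4]{CHMSSb}. The chains \eqref{eq:chain} now begin with
\begin{displaymath}
[G(\Sigma),G(\Sigma)]\subseteq N(\Sigma)\cap\ker\Delta\subsetneq N(\Sigma).
\end{displaymath}
The correction in the proof above uses the exact values of the $f_k$ on twists, so it says nothing about other quasimorphisms. This suggests a further problem:
\begin{quote}
Is there a hameomorphism $\varphi$ of $\Sph$ with $\Delta(\varphi)\ne0$ which is annihilated by every homogeneous quasimorphism that is $C^0$-continuous on $G(\Sph)$ and Hofer-Lipschitz on $\Ham(\Sph)$?
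\end{quote}
\end{remark}

\end{document}
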